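\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Exact Lagrangians of unbounded topology]{Exact Lagrangians of unbounded topology in some plumbings and Milnor fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\maketitle

\noindent{\bf Abstract}
In every dimension $2n\geq 4$, we find Weinstein domains containing closed exact Lagrangians of infinitely many homotopy types, which answers a question of Lazarev. In dimension four, a single Weinstein domain contains every closed surface, and a Milnor fiber contains orientable surfaces of all genera unless the singularity is simple or parabolic.

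\section{Introduction}

\subsection{Introduction}
The {\em closed exact Lagrangians} of a fixed Weinstein domain tend to have very few topological types. Here are some instances.
In a cotangent bundle, they all have the homotopy type of the base \cite{Abouzaid,Kragh}.
In the four-dimensional Milnor fiber of a simple singularity, they are spheres \cite{Ritter}, and Keating \cite{KeatingTori} found tori in the other four-dimensional Milnor fibers.
In an $A_2$-plumbing of dimension at least six, those with vanishing Maslov class are homology spheres \cite{AS}.
There are infinite families of Lagrangians that are distinct up to Hamiltonian isotopy, such as those of \cite{STW}, but the members of these families are diffeomorphic to each other.

This suggests asking whether the number of topological types is always finite.
Building on \cite{EGL}, Lazarev \cite[Corollary 1.6]{Lazarev} placed any {\em finite} list of manifolds, subject to formal conditions, in one high-dimensional Weinstein domain.
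Right after that corollary, he raised the question of whether a Weinstein domain can contain closed exact Lagrangians of {\em infinitely} many homotopy types.
His construction enlarges the domain for each new Lagrangian, so an infinite list leads to a manifold of infinite type.
To our knowledge, the question has remained open.

We show that the answer is yes in all dimensions $2n\geq4$, and that even the Betti numbers of the Lagrangians can be unbounded.

\subsection{Results}
Throughout the paper, $n\geq 2$ and
\[N:=S^1\times S^{n-1}.\]
We write $kN$ for the connected sum of $k$ copies of $N$, with $0N=S^n$. For $n=2$, this is the orientable surface of genus $k$.

\begin{theorem}[Technical statement is Theorem \ref{thm main}]
\label{intro main}
Suppose that, in an exact symplectic manifold, a closed exact Lagrangian $Q$ meets an exact Lagrangian copy of $N$ transversally at a single point. Then $Q\#kN$ embeds as an exact Lagrangian for every $k\geq0$.
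\end{theorem}

The basic example is the plumbing of $T^*N$ and $T^*Q$ at one point. Taking $Q=S^n$ already answers Lazarev's question. In dimension four, one can do as well as possible.

\begin{theorem}[Proved as Corollary \ref{cor all surfaces}]
\label{intro surfaces}
There is a simply connected Weinstein domain of dimension four in which every closed connected surface, orientable or not, embeds as an exact Lagrangian.
\end{theorem}

The same behavior occurs in familiar spaces. For a finite tree $T$, let $P_n(T)$ be the plumbing of copies of $T^*S^n$ along $T$. A {\em star} is a tree with a vertex adjacent to all the others.

\begin{theorem}[Technical statement is Theorem \ref{thm tree}]
\label{intro tree}
If $T$ is not a Dynkin diagram, an affine Dynkin diagram, or a star, then $P_n(T)$ contains $kN$ as an exact Lagrangian for every $k\geq 0$.
\end{theorem}

\begin{theorem}[Technical statement is Theorem \ref{thm Milnor}]
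\label{intro Milnor}
The Milnor fiber of an isolated hypersurface singularity in $\C^3$ contains closed orientable exact Lagrangians of every genus if and only if the singularity is neither simple nor parabolic.
\end{theorem}

For instance, the affine surface $\{x^2+y^3+z^7=1\}$ contains exact Lagrangians of every genus.

\subsubsection{The idea for Theorem \ref{intro main}}
Our argument has some resemblance to Lee's construction of Lefschetz fibrations on cotangent bundles and plumbings \cite{Lee}.
Lee modifies a handle decomposition of the base so that the attaching sphere of each top handle, after a Legendrian isotopy, runs along the lower handles. A Lagrangian sphere, namely the vanishing cycle, is then obtained by smoothing the skeleton there.
He also treats a plumbing as a handle attachment along the boundary of a cotangent fiber.

We too read off Lagrangians from handles, but with the attaching sphere held fixed and the decomposition varying.
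We take a handle decomposition of the $k$-fold cover of $N$ with a single top handle, and push it down to $N$.
The top handle now wraps $k$ times around $N$. Nevertheless, for a suitable decomposition, the conormal lift of its boundary is Legendrian isotopic to the boundary of a cotangent fiber, whatever $k$ is.
The lower handles give an exact Lagrangian filling of this sphere, with $k-1$ double points coming from crossings of handles in $N$.
All of these double points have action zero, so surgery removes them without destroying exactness, and each surgery adds a copy of $N$.

For $n=2$, the resulting filling is a close relative of the conjugate Lagrangians of Shende, Treumann, Williams and Zaslow \cite{STWZ}.

\subsubsection{The idea for Theorems \ref{intro tree}--\ref{intro Milnor}}
It suffices to find an exact copy of $N$ and a sphere meeting it once.
As in Keating's construction of tori \cite{KeatingTori}, the copy of $N$ comes from two spheres meeting at two points with equal actions.
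We find these spheres in one tree with six vertices, and reduce the other trees to that one.

\begin{remark}
Our Lagrangians have large fundamental groups, and we say nothing about Betti numbers of simply connected ones. We also do not claim that they are regular in the sense of \cite{EGL}.
\end{remark}

\section{Preliminaries}

\subsection{Conventions}
Let $(X,\lambda)$ be an exact symplectic manifold of dimension $2n$. Closed Lagrangians are connected and embedded, unless stated otherwise.
A {\em primitive} of an exact Lagrangian immersion is a function whose differential is the pullback of $\lambda$.
A transverse double point is {\em balanced} if the chosen primitive has the same value on its two sheets.

Cotangent bundles carry the form $\lambda_{can}=p\,dq$, so that $f$ is a primitive on the graph of $df$.

Let $L\subset X$ be a closed exact Lagrangian that meets some other Lagrangians transversally at distinct points. By Weinstein's theorem, a neighborhood of $L$ is a disk cotangent bundle of $L$ in which the other Lagrangians are cotangent fibers. The closed form $\lambda-\lambda_{can}$ is exact on this neighborhood, because it is exact on $L$.

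\subsection{Lagrangian surgery}
We recall the surgery of Polterovich \cite{Polterovich}. Identify $T^*\R^n$ with $\C^n$ by $q+ip$.
If $\gamma$ is an embedded curve in $\C\setminus\{0\}$ that is disjoint from $-\gamma$, then
\[H_\gamma:=\{\gamma(t)u \mid u\in S^{n-1}\subset\R^n\}\]
is an embedded Lagrangian, which we call a {\em neck}. If the two ends of $\gamma$ follow the rays $e^{i\theta_1}\R_{>0}$ and $e^{i\theta_2}\R_{>0}$, the neck joins the planes $e^{i\theta_1}\R^n$ and $e^{i\theta_2}\R^n$.

\begin{lemma}
\label{lem surgery}
A balanced double point of an exact Lagrangian immersion can be removed by a surgery in an arbitrarily small ball, so that the result is exact and has the same primitive outside the ball.

Suppose in addition that, in a cotangent bundle, the two sheets are the graphs of $df_1$ and $df_2$, both oriented by one orientation of the base. If the corresponding critical point of $f_2-f_1$ has index $1$, the surgery can be chosen compatibly with these orientations.
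\end{lemma}

\begin{proof}
Choose a Darboux ball in which the sheets are $\R^n$ and $i\R^n$. There, $\lambda=\lambda_0+dG$ with $\lambda_0=\frac12(p\,dq-q\,dp)$.
Since $\lambda_0$ vanishes on both planes, the primitive minus $G$ is constant on each sheet. The two constants agree because the point is balanced.

On a neck, $\lambda_0$ restricts to $-\frac12|\gamma|^2\,d(\arg\gamma)$. Thus it is enough to find a curve $\gamma$ that comes in along $\R_{>0}$, leaves along $i\R_{>0}$, and satisfies
\[\int|\gamma|^2\,d(\arg\gamma)=0.\]
Cutting the corner close to the origin contributes a small positive amount. We cancel it by a small bump of $\gamma$ below the real axis. The argument of $\gamma$ stays in $(-\pi/4,\pi/2]$, so $\gamma$ is disjoint from $-\gamma$. This proves the first claim.

For the second, let $E$ be the Hessian of $f_2-f_1$. A linear symplectic shear takes the tangent planes of the sheets to $\R^n$ and $\{(q,Eq)\}$. The shear $(q,p)\mapsto(q-E^{-1}p,p)$ then takes them to $\R^n$ and $\{(0,Eq)\}$.
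As $\det E<0$, we may choose the Darboux ball so that $\R^n$ has its standard orientation and $i\R^n$ has the opposite of its standard one.
Along $H_\gamma$, the direction $\partial_t$ points radially inward on $\R^n$ and radially outward on $i\R^n$. Hence these two orientations extend over the neck.
\end{proof}

If the immersed manifold is connected and oriented, a surgery compatible with the orientation changes it by a connected sum with $N$.

\part{Lagrangians in the plumbing of two cotangent bundles}

\section{Preparations}
\label{section preparations}
In Sections \ref{section preparations} and \ref{section proof}, we fix $k\geq1$ and $0<\epsilon<\frac1{10k}$.

\subsection{A cover of $N$}
Give $\widetilde N:=\R/k\Z\times S^{n-1}$ the product metric, where $S^{n-1}\subset\R^n$ is the unit sphere.
Let $\rho_s$ be the rotation by the angle $2\pi s/k$ in the first two coordinates of $\R^n$, and put $\rho:=\rho_1$. The map
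\[\sigma(s,z):=(s+1,\rho z)\]
generates a free action of $\Z/k$ by orientation-preserving isometries. Its quotient map is the covering
\[\varpi:\widetilde N\to N=\R/\Z\times S^{n-1},\qquad \varpi(s,z)=(s,\rho_{-s}z).\]
We use the same letters $\sigma$ and $\varpi$ for the induced maps of cotangent bundles, which preserve $\lambda_{can}$.

Let $z_0:=(1,0,\dots,0)$. The points $\rho^jz_0$, for $j\in\Z/k$, are at distance at least $2\pi/k$ from each other. We set
\[a(z):=\dist(z,z_0),\qquad r(z):=\dist(z,-z_0)=\pi-a(z),\]
and we write $|s|$ for the distance from $s$ to $0$ in $\R/k\Z$.

\subsection{A handle decomposition of the cover}
Let $R\subset\R^2$ be the rectangle $[\epsilon,k-\epsilon]\times[-\pi+\epsilon,\pi-\epsilon]$ with rounded corners.
We round inside the four corner squares of side $\epsilon$, by strictly convex arcs, and symmetrically in the second coordinate.
For $0<t\leq1$, let $R_t$ be the image of $R$ under the homothety with ratio $t$ and center $(k/2,0)$. Define
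\[P_t:=\{(s,z) \mid 0<s<k,\ (s,r(z))\in R_t\}\subset\widetilde N.\]
Using $s$ and normal coordinates about $-z_0$, we see that $P_t$ is a smooth convex body of revolution. In particular, it is a ball.

The ball $P:=P_1$ is our top handle. Its complement $\Omega:=\widetilde N\setminus\operatorname{Int}P$ is the union of three handles,
\begin{align*}
V&:=\Omega\cap\{|s|<3\epsilon,\ a<3\epsilon\} &&\text{(index $0$)},\\
B&:=\{|s|\geq3\epsilon,\ a\leq\epsilon\} &&\text{(index $1$)},\\
A&:=\{|s|\leq\epsilon,\ a\geq3\epsilon\} &&\text{(index $n-1$)}.
\end{align*}
After projecting to $N$, the only overlaps are between the slab $A$ and the tube $B$.

\begin{lemma}
\label{lem overlaps}
Let $j\neq0$ in $\Z/k$. If $y$ and $\sigma^jy$ both lie in $\Omega$, then one of them lies in $A$ and the other in $B$.
\end{lemma}

\begin{proof}
A point of $\sigma^{\pm j}V$ satisfies $|s|>1-3\epsilon>3\epsilon$ and $a>2\pi/k-3\epsilon>3\epsilon$, so it is not in $\Omega$. Thus neither point is in $V$.
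They are not both in $A$, since their $s$-coordinates differ by $j$.
They are not both in $B$, since that would give $\dist(z_0,\rho^jz_0)\leq2\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{intro main}}
\label{section proof}

\subsection{Legendrian isotopy}
Let $\Lambda_t\subset S^*\widetilde N$ be the Legendrian sphere of unit conormals to $\partial P_t$ that point into $P_t$.

\begin{lemma}
\label{lem isotopy}
For every $0<t\leq1$, the map $\varpi$ embeds $\Lambda_t$ in $S^*N$. The sphere $\varpi(\Lambda_1)$ is Legendrian isotopic to the boundary $S_x^*N$ of a cotangent fiber.
\end{lemma}

\begin{proof}
For the first claim, suppose that a covector $\xi$ at $(s,z)$ and its image $\sigma^j\xi$ both belong to $\Lambda_t$. We must show that $j=0$ in $\Z/k$.

Let $(\nu_1,\nu_2)$ be the outward unit normal of $R_t$ at $(s,r(z))$. Then $\nu_2\geq0$ and
\[\xi=-\nu_1\,ds-\nu_2\,dr,\]
where the second term is absent if $\nu_2=0$.
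The isometry $\sigma$ preserves the $ds$-component of a covector and the length of its $S^{n-1}$-component. Hence $R_t$ has the same outward normal $(\nu_1,\nu_2)$ at the point corresponding to $\sigma^j(s,z)$.

If $(\nu_1,\nu_2)\neq(0,1)$, the part of $\partial R_t$ with this normal is a point or a vertical segment. The coordinate $s$ is constant there, so $j=0$.

If $(\nu_1,\nu_2)=(0,1)$, that part is a horizontal segment, on which $r$ has a constant value $r_0\in(0,\pi)$.
The geodesic of $S^{n-1}$ of length $r_0$ that leaves $z$ in the direction $\xi$ ends at $-z_0$. So does the one that leaves $\rho^jz$ in the direction $\sigma^j\xi$.
The second geodesic is the image of the first under $\rho^j$. Therefore $\rho^j(-z_0)=-z_0$, and again $j=0$.

Thus $\varpi(\Lambda_t)$ is a Legendrian isotopy. For small $t$, the convex body $P_t$ lies in a small ball that $\varpi$ embeds in $N$. Inside that ball, we deform $\partial P_t$ radially to a round sphere about the center of $P_t$. The geodesic flow carries the inward conormals of this sphere to the fiber over its center. We take $x\in N$ to be the image of that center.
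\end{proof}

\begin{remark}
\label{rmk parametrization}
The isotopy identifies $\partial P$ with $S^*_xN$. By construction, this identification extends to a diffeomorphism from $P$ to the disk $D_x^*N$.
\end{remark}

\subsection{A Lagrangian built from the lower handles}
Choose a smooth function $\psi:[0,\epsilon)\to\R$ such that
\begin{itemize}
\item $\psi(u)=u^2/2$ near $0$, and $\psi'>0$ on $(0,\epsilon)$, and
\item the graph of $\psi'$ together with the ray $\{\epsilon\}\times[1,\infty)$ is a smooth curve in $\R^2$.
\end{itemize}
Let $D:=\dist(\cdot,P)$. Near $A$ we have $D=\epsilon-|s|$ on $\Omega$, and near $B$ we have $D=\epsilon-a$ on $\Omega$. Hence there is a smooth function $f$ on $\operatorname{Int}\Omega$ with
\[f=\psi(|s|)\text{ on }A,\qquad f=\psi(a)\text{ on }B,\qquad f=\psi(\epsilon-D)\text{ near }\partial\Omega.\]
We impose no other condition on $V$. Define
\[\widetilde F:=\operatorname{graph}(df)\ \cup\ \{c\,\xi \mid \xi\in\Lambda_1,\ c\geq1\}\subset T^*\widetilde N.\]
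By the second property of $\psi$, this is a smooth, properly embedded Lagrangian, diffeomorphic to $N$ minus a closed ball.
It is exact: the primitive $f$ extends by a constant over the conical part. We orient it as a graph over $\widetilde N$.

\begin{lemma}
\label{lem double points}
The immersion $\varpi:\widetilde F\to T^*N$ has exactly $k-1$ double points and no other self-intersections. Each is transverse and balanced, and satisfies the index condition of Lemma \ref{lem surgery}.
\end{lemma}

\begin{proof}
Suppose that $\xi$ and $\sigma^j\xi$ lie in $\widetilde F$, with $j\neq0$. By Lemma \ref{lem overlaps}, after exchanging the two covectors if necessary, $\xi$ lies over $A$ and $\sigma^j\xi$ lies over $B$. The same lemma excludes triple points.

Over $A$, a covector of $\widetilde F$ is a multiple of $ds$, and it vanishes exactly when $s=0$.
Over $B$, a covector of $\widetilde F$ annihilates $\partial_s$, and it vanishes exactly when $z=z_0$.
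These statements include the conical part. Since $\sigma$ preserves $ds$ and $\partial_s$, both covectors must vanish. So $\xi$ is the zero covector at $(0,\rho^{-j}z_0)$.
Conversely, this point does give a double point for each $j=1,\dots,k-1$.

Near it, use $s$ and normal coordinates $w\in\R^{n-1}$ about $\rho^{-j}z_0$. The two sheets are the graphs of the differentials of their primitives,
\[f_1=\tfrac12s^2\quad\text{and}\quad f_2=\tfrac12|w|^2.\]
Both primitives vanish at the double point, and $f_2-f_1$ has a nondegenerate critical point of index $1$. As $\sigma$ preserves orientation, both sheets are oriented by the same orientation of the base.
\end{proof}

\subsection{Fillings of the boundary of a cotangent fiber}

\begin{proposition}
\label{prop filling}
For every $k\geq1$ and $x\in N$, there is a properly embedded exact Lagrangian $F_k\subset T^*N$ that agrees with $T^*_xN$ outside a compact set. It is diffeomorphic to $T^*_xN\#kN$ by a map that is the identity outside a compact set.
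\end{proposition}

\begin{proof}
Since diffeomorphisms of $N$ act transitively, we may take $x$ as in Lemma \ref{lem isotopy}.
Apply Lemma \ref{lem surgery} at the $k-1$ double points of Lemma \ref{lem double points}. We obtain an embedded exact Lagrangian, diffeomorphic to $kN$ minus a closed ball, which outside a compact set is the cone over $\varpi(\Lambda_1)$.

Extend the Legendrian isotopy of Lemma \ref{lem isotopy} to a contact isotopy of $S^*N$. Lift it to a homogeneous Hamiltonian isotopy of the complement of the zero section, and cut off the Hamiltonian near the zero section.
The time-one image $F_k$ of our Lagrangian agrees with $T_x^*N$ outside a compact set. The last claim follows from Remark \ref{rmk parametrization}.
\end{proof}

\begin{theorem}[=Theorem \ref{intro main}]
\label{thm main}
Let $(X,\lambda)$ be an exact symplectic manifold of dimension $2n\geq4$. Let $L$ and $Q$ be closed exact Lagrangians that meet transversally at exactly one point, with $L$ diffeomorphic to $N$.
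Then every neighborhood of $L\cup Q$ contains, for each $k\geq0$, a closed exact Lagrangian diffeomorphic to $Q\#kN$.
\end{theorem}

\begin{proof}
For $k=0$, take $Q$. For $k\geq1$, choose a Weinstein neighborhood $U$ of $L$, inside the given neighborhood, in which $Q$ is the fiber over a point $x$.
After scaling the cotangent fibers, we may assume that $F_k$ differs from $T^*_xN$ only in a compact subset of the interior of $U$. Then
\[(Q\setminus U)\cup(F_k\cap U)\]
is a closed embedded Lagrangian diffeomorphic to $Q\#kN$.
The form $\lambda$ is exact on both pieces. They are glued along $S^{n-1}$, which is connected, so the two primitives can be matched.
\end{proof}

\section{Examples}

\subsection{The case of surfaces}
For $n=2$, the slab and the tube project to thin annuli around two closed geodesics of a flat torus. These geodesics cross $k$ times. One crossing lies in the $0$-handle, and the others give the double points.
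The top handle is a rounded parallelogram that covers the torus almost $k$ times. Because it is convex, each normal direction occurs at only one point or along only one side, and this is the reason for Lemma \ref{lem isotopy}.

Proposition \ref{prop filling} says that one Legendrian knot in $S^*T^2$ has orientable exact fillings of every genus in $T^*T^2$. In the four-ball, by contrast, the genus of an orientable filling is determined by its boundary \cite{Chantraine}.

\begin{corollary}[=Theorem \ref{intro surfaces}]
\label{cor all surfaces}
There is a simply connected four-dimensional Weinstein domain that contains every closed connected surface as an exact Lagrangian.
\end{corollary}

\begin{proof}
Every such surface is $Q\#kT^2$, where $k\geq0$ and $Q$ is the sphere, the projective plane, or the Klein bottle.
By Theorem \ref{thm main}, it embeds as an exact Lagrangian in the plumbing of $D^*T^2$ and $D^*Q$ at one point.
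Take the boundary connected sum of these three plumbings. Then attach Weinstein $2$-handles along Legendrian knots that normally generate its fundamental group.
\end{proof}

\subsection{Aspherical examples}
Let $W$ be the domain of Corollary \ref{cor all surfaces}, and let $\Sigma_g$ be the orientable surface of genus $g$. For $n\geq3$, the Weinstein domain $W\times D^*T^{n-2}$ contains $\Sigma_g\times T^{n-2}$ as an exact Lagrangian for all $g$. Thus aspherical exact Lagrangians can also have unbounded Betti numbers.

\part{Lagrangians in plumbings of spheres}

\section{Plumbings along trees}

\begin{definition}
Let $T$ be a finite tree. A {\em $T$-configuration} in $(X,\lambda)$ is a collection of embedded Lagrangians diffeomorphic to $S^n$, one for each vertex of $T$. Two of them are required to meet transversally at one point if their vertices are adjacent, and to be disjoint otherwise.
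\end{definition}

We use the same name for a vertex and its sphere. The spheres are exact because $n\geq2$. The zero sections of $P_n(T)$ form a $T$-configuration.

Let $\Gamma$ be the tree with vertices $S,S_1,S_2,S_3,S_4,Q$, in which $S$ is adjacent to each $S_i$, and $Q$ is adjacent to $S_1$.

\subsection{The tree with six vertices}

\begin{lemma}
\label{lem six}
Given a $\Gamma$-configuration, there is an exact Lagrangian $L$, diffeomorphic to $N$, that meets $Q$ transversally at one point.
\end{lemma}

\begin{proof}
We first choose a Morse function $\delta$ on $S$. Start with a height function. In two small flow boxes with no flow line in common, create a canceling pair of indices $(0,1)$ and a canceling pair of indices $(n-1,n)$.
Let $y_1$ and $y_2$ be the new critical points of index $1$ and $n-1$ in the first and second box, respectively. No flow line joins them. By the rearrangement theorem \cite[Theorem 4.1]{Milnor}, we may arrange that
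\[\delta(y_1)=\delta(y_2).\]
After composing with a diffeomorphism, the two minima of $\delta$ are $x_1,x_2$ and the two maxima are $x_3,x_4$, where $x_i:=S\cap S_i$.

Work in a Weinstein neighborhood of $S$ in which $S_i$ is the fiber over $x_i$.
Let $\beta$ be a function equal to $1$ near $x_1,x_2$ and to $0$ near $x_3,x_4$. Put
\[f_1:=\beta\delta,\qquad f_2:=(\beta-1)\delta,\]
and scale $\delta$ so that the graphs of $df_1$ and $df_2$ lie in the neighborhood. Note that $f_1-f_2=\delta$.

Near $x_1$, in Morse coordinates, the graph of $df_1$ is $(1+ic)\R^n$ for some $c>0$, the sphere $S_1$ is $i\R^n$, and the graph of $df_2$ is $\R^n$.
Join the first two by a small neck whose curve lies in the open upper half-plane. This neck avoids $\R^n$. Do the same at $x_2$, and call the resulting sphere $K_1$.
The function $f_2$ has minima at $x_3$ and $x_4$, near which $f_1$ vanishes. In the same way, we join its graph to $S_3$ and $S_4$ and obtain a sphere $K_2$.

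The spheres $K_1$ and $K_2$ are disjoint near the points $x_i$. Hence they meet only at the two points over $y_1$ and $y_2$, and they do so transversally.
Write $\lambda=\lambda_{can}+dG$ near $S$. On the graph part of $K_i$, a primitive of $\lambda$ is $f_i+G$, and it extends over $K_i$.
The difference of the two primitives is $\delta(y_1)=\delta(y_2)$ at both intersection points. After adding a constant to one primitive, both points are balanced.

Orient $K_1$ and $K_2$ by projecting their graph parts to $S$. The function $f_1-f_2$ has index $1$ at $y_1$, and $f_2-f_1$ has index $1$ at $y_2$. Lemma \ref{lem surgery} therefore applies at both points and gives an oriented exact Lagrangian $L$.
It is a connected sum of two spheres with one further handle, so $L\cong N$.
Away from $S$, the Lagrangian $L$ coincides with $S_1\cup\dots\cup S_4$. Thus it meets $Q$ exactly once.
\end{proof}

\subsection{Changing the tree}

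\begin{lemma}
\label{lem chain}
Let $C_0,\dots,C_m$, with $m\geq1$, be consecutive spheres along a path in a $T$-configuration. Then there is a Lagrangian $C\cong S^n$ such that
\begin{enumerate}
\item $C$ is disjoint from $C_1,\dots,C_{m-1}$, and
\item a sphere of the configuration that is not on the path meets $C$ transversally at one point if it is adjacent to the path, and is disjoint from $C$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
On each $C_i$, choose a small Morse function $g_i$ with only two critical points. We place its minimum at $C_{i-1}\cap C_i$ if $i>0$, and its maximum at $C_i\cap C_{i+1}$ if $i<m$.
Near $C_i\cap C_{i+1}$, use a Darboux chart in which the two spheres are $\R^n$ and $i\R^n$. Choosing the functions to be standard quadratic forms there, the graphs of $dg_i$ and $dg_{i+1}$ become
\[(-1+ic)\R^n\quad\text{and}\quad(-c+i)\R^n\]
for a small $c>0$. Join them by a neck whose curve lies in the open second quadrant. This neck avoids $\R^n$ and $i\R^n$.

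Let $C$ be the resulting connected sum of the graphs. If $0<i<m$, both zeros of $dg_i$ have been removed, which gives (1).
Since $T$ is a tree, a sphere adjacent to the path meets it at a single point. Near that point, the sphere is a cotangent fiber of some $C_i$, so it meets the graph of $dg_i$ once. This gives (2).
\end{proof}

Let $T_{p,q,r}$ be the tree with a center $c$ and three legs having $p-1$, $q-1$ and $r-1$ further vertices.

\begin{theorem}[=Theorem \ref{intro tree}]
\label{thm tree}
Let $T$ be a finite tree that is not a Dynkin diagram, an affine Dynkin diagram, or a star. If $(X,\lambda)$ contains a $T$-configuration, then it contains $kN$ as an exact Lagrangian for every $k\geq0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem six} and Theorem \ref{thm main}, it is enough to find a $\Gamma$-configuration. The tree $T$ is not a path, so one of the following cases occurs.

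\smallskip
\noindent{\em Case 1. Some vertex has degree at least four.}
Since $T$ is not a star, one of the neighbors of that vertex is not a leaf. Then $\Gamma$ is a subtree of $T$.

\smallskip
\noindent{\em Case 2. All degrees are at most three, and at least two vertices have degree three.}
Choose a path between two vertices of degree three whose interior vertices have degree two. Together with the four vertices adjacent to it, this path forms an affine diagram of type $D$.
As $T$ is larger than this diagram, one of those four vertices has another neighbor $Q$.
Apply Lemma \ref{lem chain} to the path. The new sphere, the four adjacent spheres and $Q$ form a $\Gamma$-configuration.

\smallskip
\noindent{\em Case 3. $T=T_{p,q,r}$.}
The hypothesis means that $\frac1p+\frac1q+\frac1r<1$. So $T$ contains $T_{2,3,7}$, $T_{2,4,5}$ or $T_{3,3,4}$. We reduce each of these to the next, and the last one to Case 2. The legs are listed outward from $c$, and $C$ denotes the sphere given by Lemma \ref{lem chain}.
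\begin{itemize}
\item Let $T_{2,3,7}$ have the legs $(d_1)$, $(b_1,b_2)$, $(a_1,\dots,a_6)$. Use the path $a_5,\dots,a_1,c,b_1,b_2$. Then $c$ with the legs
\[(b_1),\quad(d_1,C,a_6),\quad(a_1,a_2,a_3,a_4)\]
is a $T_{2,4,5}$-configuration.
\item Let $T_{2,4,5}$ have the legs $(d_1)$, $(b_1,b_2,b_3)$, $(a_1,\dots,a_4)$. Use the path $a_3,a_2,a_1,c,b_1,b_2,b_3$. Then $c$ with the legs
\[(a_1,a_2),\quad(b_1,b_2),\quad(d_1,C,a_4)\]
is a $T_{3,3,4}$-configuration.
\item Let $T_{3,3,4}$ have the legs $(a_1,a_2)$, $(b_1,b_2)$, $(d_1,d_2,d_3)$. Use the path $a_2,a_1,c,b_1,b_2$. Then $a_1,b_1,c,d_1,C,d_2,d_3$ form a configuration with the edges
\[ca_1,\quad cb_1,\quad cd_1,\quad d_1C,\quad d_1d_2,\quad d_2d_3.\]
Its tree falls under Case 2.\qedhere
\end{itemize}
\end{proof}

\begin{remark}
\label{rmk semidefinite}
A closed orientable Lagrangian surface of genus $g$ has self-intersection number $2g-2$. Thus $g\leq1$ if the ambient intersection form is negative semidefinite. In particular, for $n=2$, the Dynkin and affine Dynkin diagrams must be excluded from Theorem \ref{thm tree}. We do not treat the stars with five or more leaves.
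\end{remark}

\section{An application}
We now determine which genera occur in four-dimensional Milnor fibers. The {\em parabolic} singularities are those of types $\widetilde E_6$, $\widetilde E_7$ and $\widetilde E_8$. The {\em cusp} singularity of type $T_{p,q,r}$, where $\frac1p+\frac1q+\frac1r<1$, is $x^p+y^q+z^r+axyz$ with $a\neq0$.

We use the following known results.
\begin{enumerate}
\item[(a)] Simple and parabolic singularities in three variables have negative semidefinite intersection forms. Every other isolated singularity in three variables is a cusp of type $T_{3,3,4}$, $T_{2,4,5}$ or $T_{2,3,7}$, or is adjacent to one. These facts are part of Arnold's classification; see \cite{AGV}.
\item[(b)] If $f$ is adjacent to $g$, then the Milnor fiber of $g$ has an exact symplectic embedding into the completed Milnor fiber of $f$ \cite[Lemma 9.9]{KeatingFree}.
\item[(c)] The Milnor fiber of the cusp $T_{p,q,r}$ contains a $T_{p,q,r}$-configuration. It consists of all but one of the vanishing cycles described in \cite{KeatingTori}; one omits an endpoint of the double edge in their Dynkin diagram.
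\item[(d)] In the four-dimensional Milnor fiber of a simple singularity, every closed orientable exact Lagrangian is a sphere \cite{Ritter}. That of a parabolic singularity contains an exact Lagrangian torus \cite{KeatingTori}.
\end{enumerate}

\begin{theorem}[=Theorem \ref{intro Milnor}]
\label{thm Milnor}
Let $f:(\C^3,0)\to(\C,0)$ have an isolated critical point at $0$. The set of genera of closed orientable exact Lagrangians in its Milnor fiber is
\begin{itemize}
\item $\{0\}$ if $f$ is simple,
\item $\{0,1\}$ if $f$ is parabolic, and
\item the set of all nonnegative integers otherwise.
\end{itemize}
\end{theorem}

\begin{proof}
A vanishing cycle gives genus $0$. The first two cases are known, and follow from (a), (d) and Remark \ref{rmk semidefinite}.

In the third case, (a), (b) and (c) give a configuration of type $T_{3,3,4}$, $T_{2,4,5}$ or $T_{2,3,7}$ in the completed Milnor fiber of $f$. By Theorem \ref{thm tree}, the completion contains a closed orientable exact Lagrangian of every genus. The backward Liouville flow carries each of them into the Milnor fiber.
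\end{proof}

\end{document}
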